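\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}
\def\a{\alpha}
\def\br{\mathbf R}
\def\bz{\mathbf Z}
\def\ft{\mathbf F_2}
\def\bs{\mathbb S}
\def\ca{\mathcal A}
\def\cv{\mathcal V}
\def\ot{\otimes}
\def\Si{\Sigma}
\def\teta{\widetilde\eta}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\sq}{Sq}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Embeddings of projective spaces]
{Asymptotically optimal embeddings of real projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement of results}\label{intro}
We construct new smooth embeddings of the real projective space $P^n$ in
Euclidean space. As usual, $\a(n)$ is the sum of the binary digits of $n$.

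\begin{thm}\label{main1} There is a constant $C$ such that, for every even
$n>0$, $P^n$ embeds in $\br^m$ whenever
$$m\ge 2n-6\a(n)+6\log_2\a(n)+C.$$
\end{thm}

\begin{thm}\label{main2} Let $n$ be any positive integer.
\begin{enumerate}
\item $P^n$ embeds in $\br^{2n-2\a(n)+2\lceil\log_2\a(n)\rceil+7}$.
\item $P^{8n+4}$ embeds in $\br^{16n-1}$ if $\a(n)\ge6$, and in $\br^{16n-7}$
if $\a(n)\ge9$.
\end{enumerate}
\end{thm}

\begin{cor}\label{dens} For all $n$ in a set of natural density $1$, both the
immersion dimension and the embedding dimension of $P^n$ are
$$2n-6\a(n)+O(\log\log n).$$
\end{cor}

Davis and Zelov (\cite{DZ}) embedded $P^{8n+4}$ in $\br^{16n+1}$ for
$\a(n)>2$. Theorem \ref{main2}(2) lowers this by 2 and by 8 dimensions, and
Theorem \ref{main1} lowers it by $6\a(n)-O(\log\a(n))$.
For large $\a(n)$, the best earlier embeddings of $P^n$ known to us
(\cite{MM}, \cite{St}, \cite{MR}) are in dimension about $2n-\a(n)$, and so
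are the best earlier immersions. Milgram (\cite{Mil}) immersed $P^n$ in
$\br^{2n-\a(n)-4}$ for $n\equiv7$ mod 8, and Davis, Dula, Gonz\'alez, and
Mahowald (\cite{DDGM}) gained one more dimension for $n=2^e-1$, $e\ge7$.
The embeddings of Theorem \ref{main2}(1) are below both of these bounds once
$\a(n)\ge23$.

Theorem \ref{main1} is best possible apart from the value of $C$. Indeed, Davis
(\cite{D84}) proved that
\begin{equation}\label{davis}
P^{2(d+\a(d)-1)}\text{ does not immerse in }\br^{4d-2\a(d)}.
\end{equation}
Take $d$ divisible by $2^j$ with $\a(d)=2^j$, and let $n=2(d+2^j-1)$. Then
$\a(n)=2^j+j$, and $P^n$ does not immerse in dimension
$2n-6\a(n)+6j+4$, which exceeds $2n-6\a(n)+6\log_2\a(n)-2$.
The restriction to even $n$ cannot be removed, because James (\cite{J}) showed
that $P^n$ does not immerse in $\br^{2n-2\a(n)-2}$ when $n=2^e-1$. For those $n$,
Theorem \ref{main2}(1) is within $2\lceil\log_2e\rceil+8$ of optimal.
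We do not compute $C$, and we prove no new nonimmersions; the lower bound in
Corollary \ref{dens} comes from (\ref{davis}).

Our obstruction is the stable cohomotopy Euler class. Its use for this problem
was proposed by Gonz\'alez (\cite{G}), with Stolz's work \cite{Sto} as a model.
We show that divisibility of certain binomial coefficients by $2^s$ forces this
class to have Adams filtration at least $s$. Such coefficients have long been
used to evaluate $bo$-primary obstructions (\cite{DM75}, \cite{DZ}). Our
induction borrows from \cite{DDGM}, where the approach is attributed to Mahowald,
the use of a cellular diagonal and the cancellation of obstructions in symmetric
pairs. The difference is that we apply these ideas to liftings in the Adams
filtration, rather than to geometric dimension. The vanishing line of slope $1/2$
then gives Theorem \ref{main2}. For even $n$ we also eliminate the
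$v_1$-periodic part of the obstruction, after which a line of slope $1/6$ applies.

\section{Proof of embeddings}\label{emb}
Here we derive the results of Section \ref{intro} from Theorems \ref{filt} and
\ref{van}, which are proved in the two remaining sections. Homology and
cohomology have coefficients in $\ft$ unless stated otherwise, and $\ca$ is the
Steenrod algebra.

Let $G$ be the dihedral group of signed $2\times2$ permutation matrices, and
$\rho$ its standard representation. It has real characters $\lambda$, the product
of the nonzero entries, and $\lambda'$, the sign of the underlying permutation.
The group acts freely on the manifold $V$ of orthonormal pairs $(v,v')$ in
$\br^{n+1}$, and $B=V/G$ is a closed $(2n-1)$-manifold. We regard representations
of $G$ as vector bundles over $B$ and over $BG$. The Euler class of a bundle
$\zeta$ over a space $X$ is the stable map $X^{-\zeta}\to X_+\to S^0$.

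\begin{prop}[\cite{H}, \cite{C}]\label{red} If $2m\ge3(n+1)$ and the Euler
class of $m\lambda$ over $B$ is zero, then $P^n$ embeds in $\br^m$.
\end{prop}
\begin{proof} An $m$-plane bundle over a complex of dimension less than
$2(m-1)$ has a nowhere zero section if its Euler class is zero (\cite[\S2]{C}).
So there is a $G$-map $V\to S(m\lambda)$. To distinct lines with unit
vectors $a,b$, assign the pair $((a+b)/|a+b|,(a-b)/|a-b|)$. This is well defined
in $V/\ker\lambda$, and interchanging the lines acts by an element on which
$\lambda=-1$. We obtain a $\bz/2$-map from $P^n\times P^n$ minus its diagonal to
$S^{m-1}$. By Haefliger's theorem \cite{H}, such a map yields a smooth
embedding when $2m\ge3(n+1)$.
\end{proof}

The manifold $V$ is a regular level set of the Gram map
$(n+1)\rho\to\operatorname{Sym}^2\rho=1+\lambda+\lambda'$. Hence $m\lambda-TB$ is
the virtual bundle
$$W_m=1+(m+1)\lambda+\lambda'-(n+1)\rho.$$
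For any integer $m$, put
$$T_m=BG^{W_m},\qquad k=2n-1-m.$$
The bottom cell of the Thom spectrum $T_m$ has dimension $-k$. For $m\ge0$, Atiyah
duality turns the Euler class of $m\lambda$ into the composite
$S^0\to B^{-TB}\to B^{W_m}$. Call its image $e_m\in\pi_0(T_m)$. The inclusion
$T_m\to T_{m+1}$ takes $e_m$ to $e_{m+1}$. Since $V$ is $(n-2)$-connected,
$\pi_0(B^{W_m})\to\pi_0(T_m)$ is bijective for $m>n$. Thus
\begin{equation}\label{crit}
P^n\text{ embeds in }\br^m\text{ if }2m\ge3(n+1)\text{ and }e_m=0.
\end{equation}

Recall that $H^*(BG)=\Lambda[w]$, where $\Lambda=\ft[x,y]/(xy)$,
$x=w_1(\lambda)$, $y=w_1(\lambda')$, and $w=w_2(\rho)$. Also $w_1(\rho)=x+y$.
So $H^*(T_m)=\Lambda[w]U$, with $U$ the Thom class.

\begin{lem}\label{sq1} If $m$ is odd, $H^*(T_m)$ is $\sq^1$-acyclic.
Consequently the integral homology of $T_m$ is killed by $2$, and its homotopy
groups are finite $2$-groups.
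\end{lem}
\begin{proof} The class $w_1(W_m)=y+(n+1)(x+y)$ is $x$ or $y$, and
$\sq^1w=(x+y)w$. So for $z=w^jU$, $\sq^1z$ is $xz$ or $yz$. In the first case,
$\sq^1(x^{2i}z)=x^{2i+1}z$ and $\sq^1(y^{2i+1}z)=y^{2i+2}z$ for $i\ge0$, so that
$\Lambda z$ is acyclic. The second case is symmetric.
\end{proof}

The following two theorems contain the substance of the paper.

\begin{thm}\label{filt} Let $p=\lfloor n/2\rfloor$, $N\ge1$, and $s\ge0$. If
$2^s$ divides $\binom Nu$ for all $u$ with $N-p\le u\le p$, then $e_{2N+1}$ has
Adams filtration at least $s$.
\end{thm}

\begin{thm}\label{van} There is an integer $c\ge0$ with the following property.
Suppose $n$ is even, $m$ is odd, $k=2n-1-m\ge0$, and $r\ge k+c$. Then
$\pi_0(T_{m-8r})\to\pi_0(T_m)$ kills every element of Adams filtration greater
than $k/6+c$.
\end{thm}

The hypothesis of Theorem \ref{filt} will be checked by counting carries.

\begin{lem}\label{carry} If $q\ge1$ and both $\lfloor u/2^\ell\rfloor$ and
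$\lfloor(N-u)/2^\ell\rfloor$ lie in $\{q-1,q\}$, then $2^{\a(q)-1}$ divides
$\binom Nu$. In particular, if $2p-N\le2^\ell$, the hypothesis of Theorem
\ref{filt} holds for $0\le s\le\a(p)-\ell-1$.
\end{lem}
\begin{proof} The binary expansions of $q$ and $q-1$ have $\a(q)-1$ ones in
common. Each produces a carry in the addition of $u$ and $N-u$, and Kummer's
theorem applies. For the second statement take $q=\lfloor p/2^\ell\rfloor$,
so that $\a(q)\ge\a(p)-\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Adams (\cite[2.1]{A}) proved that, if an $\ca$-module $H$ is $\sq^1$-acyclic and
zero in negative degrees, then $\ext^{s,t}_\ca(H,\ft)=0$ for
$t-s<2s-\epsilon(s)$. Here $\epsilon(s)=0,1,2,2$ for $s\equiv0,1,2,3$ mod 4.
The function $2s-\epsilon(s)$ is increasing. So, by Lemma \ref{sq1}, for odd $m$ we have
$e_m=0$ provided that $e_m$ has filtration at least $s$ and
\begin{equation}\label{ineq} k<2s-\epsilon(s).\end{equation}

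(1) Put $a=\a(n)$, $\ell=\lceil\log_2a\rceil$, $\delta=a-\ell-3$, and
$N=n-\delta$. The asserted dimension is $m=2N+1$. If $\delta\le0$, use Whitney's
theorem. Otherwise $n\ge2^a-1\ge4\delta+1$, so $2m\ge3(n+1)$. We have
$2p-N\le\delta\le2^\ell$ and $\a(p)\ge a-1$. By Lemma \ref{carry} and Theorem
\ref{filt}, $e_m$ has filtration at least $s=\delta+1$. Since $k=2s-4$,
(\ref{ineq}) holds, and (\ref{crit}) applies.

(2) For $P^{8n+4}$ we have $p=4n+2$. First let $N=8n-1$, so that $k=8$ and
$4n-3\le u\le4n+2$. Lemma \ref{carry}, with $\ell=2$ and $q=n$, shows that
$2^{\a(n)-1}$ divides each $\binom Nu$. If $\a(n)\ge6$ we may take $s=5$, and
(\ref{ineq}) holds.

Next let $N=8n-4$, so that $k=14$ and $4n-6\le u\le4n+2$. The lemma gives the
same divisibility for $4n-4\le u\le4n$. The coefficients for $u=4n+1$ and $4n+2$
arise from $\binom N{4n}$ on multiplying successively by $\frac{4n-4}{4n+1}$ and
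$\frac{4n-5}{4n+2}$, so they are at least as divisible by 2. The remaining two
follow by symmetry. If $\a(n)\ge9$ we may take $s=8$, and (\ref{ineq}) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $n=2p$ and $a=\a(n)=\a(p)$. With $c$ as in Theorem \ref{van}, set
$$\ell=\lceil\log_2(27a+4c+1)\rceil,\qquad s=a-\ell-1,\qquad k=6(s-c-1).$$
Then
$$m=2n-1-k=2n-6a+6\ell+6c+11=2n-6a+6\log_2a+O(1).$$
It suffices to embed $P^n$ in $\br^m$ for all large even $n$, since finitely
many exceptions can be absorbed into $C$. If $k<0$, Whitney's theorem does this.

Suppose $k\ge0$. Let $r=k+c$, and define $N$ by $2N+1=m-8r$. Then
$$2p-N=1+\tfrac92k+4c\le27a+4c+1\le2^\ell.$$
As $a\le\log_2n$, for large $n$ we have $N\ge1$ and $2m\ge3(n+1)$. By Lemma
\ref{carry} and Theorem \ref{filt}, $e_{m-8r}$ has filtration at least
$s>k/6+c$. Its image $e_m$ is zero by Theorem \ref{van}, and (\ref{crit}) gives
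the embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dens}]
Let $\ell=\lceil2\log_2\log_2n\rceil$, and write
$p=\lfloor n/2\rfloor=2^\ell q+b$ with $0\le b<2^\ell$. Since
$2^\ell\ge(\log_2n)^2$, the integers $n$ for which $\log_2n\le b\le2^\ell-2$
have density 1. Let $n$ be a large such integer.

We have $\a(2p+2)\ge\a(q)\ge\a(n)-\ell-1$. Theorem \ref{main1}, applied to
$P^{2p+2}\supset P^n$, gives the upper bound. For the lower bound, let
$d=p-\a(q)-\ell$. The number $\a(q)+\ell$ is at most the number of binary digits
of $p$, hence at most $b$. So $\lfloor d/2^\ell\rfloor=q$ and
$\a(d)\le\a(q)+\ell$. It follows that $2(d+\a(d)-1)\le n$. By (\ref{davis}),
$P^n$ does not immerse in dimension
$4d-2\a(d)\ge2n-6\a(n)-6\ell-2$.
\end{proof}

\section{Proof of the filtration theorem}\label{filtsect}
This section is devoted to Theorem \ref{filt}. From now on everything is
localized at 2. To keep track of liftings in the Adams filtration, we use
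Pstr\k agowski's stable symmetric monoidal $\infty$-category of $H\ft$-synthetic
spectra, with unit $\bs$. We need the following facts from \cite[\S4]{P} and
\cite[\S9 and Appendix A]{BHS}.

\begin{itemize}
\item[(S1)] There is a fully faithful symmetric monoidal functor $\nu$ from
spectra to synthetic spectra. It preserves sums and filtered colimits, and takes
finite spectra to compact objects. It preserves those cofiber sequences which
are short exact in homology.
\item[(S2)] Put $\bs^{a,s}=\Si^{-s}\nu S^{a+s}$, and define $\Si^{a,s}$ and
$\pi_{a,s}$ accordingly. Thus $a$ is the stem, $s$ is the filtration, and
$\Si=\Si^{1,-1}$. There is a map $\tau:\bs^{0,-1}\to\bs$. Inverting $\tau$ gives
an exact symmetric monoidal functor to spectra, with $\tau^{-1}\nu E=E$. The
objects $\bs_s=\bs^{0,-s}$, with the maps $\tau:\bs_{s+1}\to\bs_s$, form the
Whitehead tower of $\tau^{-1}\bs$, and hence a filtered commutative algebra
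$\bs_\bullet$.
\item[(S3)] For $E$ and $E'$ bounded below and of finite type,
$$[\Si^{a,s}\nu E,\nu E'/\tau]\cong\ext_\ca^{s,a+s}(H^*E',H^*E).$$
This is natural, and is compatible with composition when the left side is read
as a group of $\bs/\tau$-module maps.
\item[(S4)] Let $E$ be bounded below, with finite homotopy groups. Then the image
of $\pi_{a,s}(\nu E)\to\pi_a(E)$ consists of the elements of Adams filtration at
least $s$. Moreover $\nu E$ is $\tau$-complete. In particular
$\pi_{a,s}(\nu E)=0$ if the Adams $E_2$-term of $E$ vanishes in stem $a$ in all
filtrations $\ge s$.
\end{itemize}

Filtrations are decreasing and indexed by $\bz$. The tensor product of filtered
objects is the Day convolution, for which the associated graded functor $\gr$ is
symmetric monoidal.

\begin{lem}\label{lift} If $g:F^\bullet\to\bs_\bullet$ is a filtered map and
every $\gr^sg$ is null, then $g$ lifts through
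$\tau:\bs_{\bullet+1}\to\bs_\bullet$.
\end{lem}
\begin{proof} The right adjoint $\iota$ of $\gr$ regards a graded object as a
filtered object with zero structure maps. The cofiber of
$\bs_{\bullet+1}\to\bs_\bullet$ is the unit
$\bs_\bullet\to\iota\gr\bs_\bullet$. Its composite with $g$ is adjoint to
$\gr g$, and so is null.
\end{proof}

Let
$$X=S^\infty\times_{\bz/2}(CP^\infty\times CP^\infty),$$
where $\bz/2$ interchanges the factors. Let $\xi$ be the complex line bundle over
$X$ whose fiber over a pair of lines is their tensor product. Write
$\Theta_N=X^{-N\xi}$, and let $\gamma_N:\Theta_N\to S^0$ be the Euler class.

We filter $\Theta_N$ by divisibility of binomial coefficients. With $\ord$
denoting the 2-adic valuation, define for $i,j\ge0$
$$\omega_N(i,j)=\min\{\ord\tbinom Nu:\ 0\le u\le N,\ u\le i,\ N-u\le j\},$$
the minimum of the empty set being $\infty$. This function is symmetric and
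nonincreasing in each variable. Let $J(N,s)$ be the union of those
$CP^i\times CP^j$ with $\omega_N(i,j)\ge s$. Put
$X(N,s)=S^\infty\times_{\bz/2}J(N,s)$, and let $\Theta_N^s$ be the Thom spectrum
of $-N\xi$ over $X(N,s)$. For $s\le0$ it is all of $\Theta_N$.

\begin{thm}\label{work} For each $N\ge1$ there is a filtered map
$f_N:\nu\Theta_N^\bullet\to\bs_\bullet$ whose component of index $0$ is
$\nu\gamma_N$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{filt}, assuming Theorem \ref{work}]
The hypothesis says that $\omega_N(p,p)\ge s$. Regard $\br^{n+1}$ as a real
subspace of $\mathbf C^{p+1}$, and choose a map $h:V\to S^\infty$ which is
equivariant with respect to $\lambda'$. Then
$(v,v')\mapsto(h(v,v'),\mathbf Cv,\mathbf Cv')$ defines a map $B\to X(N,s)$.
Over $V$ the pullback of $\xi$ has the basis $v\ot v'$, which transforms under $G$
by $\lambda$. So $\xi$ pulls back to $\lambda\ot\mathbf C=2\lambda$ over $B$.
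The composite
$$\nu B^{-2N\lambda}\to\nu\Theta_N^s\to\bs^{0,-s}$$
therefore becomes the Euler class of $2N\lambda$ when $\tau$ is inverted.
Dualize it and map to $T_{2N+1}$. The result is an element of
$\pi_{0,s}(\nu T_{2N+1})$ lifting $e_{2N+1}$, and (S4) applies.
\end{proof}

Two lemmas are needed for Theorem \ref{work}.

\begin{lem}\label{wt} Let $z$ and $z'$ be pairs of nonnegative integers.
\begin{enumerate}
\item If $\binom{N+N'}N$ is odd, then
$\omega_{N+N'}(z+z')\le\omega_N(z)+\omega_{N'}(z')$.
\item If $N$ is a power of $2$, then
$\omega_{2N}(z+z')\le1+\max(\omega_N(z),\omega_N(z'))$.
\end{enumerate}
\end{lem}
\begin{proof} We may assume that the right side is finite. Let $u$ and $u'$
realize the two minima; then $u+u'$ is allowed in the minimum on the left.
Part (1) follows from the identity
$$\tbinom{N+N'}{u+u'}\tbinom{u+u'}u\tbinom{N+N'-u-u'}{N-u}
=\tbinom{N+N'}N\tbinom Nu\tbinom{N'}{u'}.$$
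For (2), let $N=2^e$. If $0\le s\le e$, then $\ord\binom Nu\le s$ exactly when
$2^{e-s}$ divides $u$. If $2^{e-s}$ divides both $u$ and $u'$, it divides their sum,
and so $\ord\binom{2N}{u+u'}\le s+1$.
\end{proof}

\begin{lem}\label{hom}
\begin{enumerate}
\item $H_*(\Theta_N^s)\to H_*(\Theta_N)$ is injective.
\item If $N$ is a power of $2$, then $c_1(\xi)^N=0$ in $H^*(X(N,1))$.
\end{enumerate}
\end{lem}
\begin{proof} (1) The module $H_*(J(N,s))$ is a $\bz/2$-equivariant summand of
$H_*(CP^\infty\times CP^\infty)$. So the Serre spectral sequence of
$X(N,s)\to B\bz/2$ injects at $E^2$ into that of $X\to B\bz/2$. The latter
collapses, as it does for every extended square. Hence the former collapses and
injects at $E^\infty$. Now apply the Thom isomorphism.

(2) We have $J(N,1)=CP^{N-1}\times CP^{N-1}$. The cohomology of an extended
square is detected by restriction to the square itself and to the product of
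$B\bz/2$ with the diagonal (\cite[\S3]{Q}). On the square, $c_1(\xi)$ is the sum
of the two generators, whose $N$th power is zero mod 2. On the diagonal, the
interchange acts trivially on the fibers of $\xi$. There $\xi$ is pulled back from
the tensor square of the Hopf bundle, and $c_1(\xi)=0$ mod 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{work}]
We first set up products. The term $(\Theta_N\wedge\Theta_{N'})^s$ of the product
filtration is the Thom spectrum over $\bigcup_{a+b=s}X(N,a)\times X(N',b)$. By
Lemma \ref{hom}(1) and the K\"unneth theorem, this filtration too is injective in
homology. By (S1), $\nu$ commutes with $\gr$ for all these filtrations. The
natural map
\begin{equation}\label{kun}
\nu\Theta_N^\bullet\ot\nu\Theta_{N'}^\bullet\to
\nu(\Theta_N\wedge\Theta_{N'})^\bullet
\end{equation}
is thus an equivalence on each $\gr^s$. It is also an equivalence in indices
$s\le0$, and hence in every index.

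Choose a cellular map $CP^\infty\to CP^\infty\times CP^\infty$ homotopic to the
diagonal. Using this same map on both factors, and the true diagonal on
$S^\infty$, we obtain a map $X\to X\times X$ homotopic to the diagonal. It carries
the part of $X$ indexed by $(i,j)$ into the union of the products of parts indexed
by $z$ and $z'$ with $z+z'=(i,j)$. It induces maps
$$\Delta:\Theta_{N+N'}\to\Theta_N\wedge\Theta_{N'}$$
with $(\gamma_N\wedge\gamma_{N'})\Delta\simeq\gamma_{N+N'}$. Under the Thom
isomorphisms, $\Delta_*$ is the usual cocommutative coproduct of $H_*(X)$.

\smallskip\noindent{\it Step 1: $N=1$.}
For every $s\ge1$, $J(1,s)$ is a single point, and $\xi$ is trivial over
$X(1,s)=B\bz/2$. So $\gamma_1$ factors through $\Theta_1/\Theta_1^1$. We define
$f_1$ by passing through the filtered object which is $\nu(\Theta_1/\Theta_1^1)$
in indices $\le0$ and zero in positive indices.

\smallskip\noindent{\it Step 2: from $N$ to $2N$, when $N$ is a power of $2$.}
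Write $\Theta=\Theta_N$ and $\Phi^s=\Theta_{2N}^{s+1}$. By Lemma \ref{wt}(2),
\begin{equation}\label{edge}
\Delta(\Phi^s)\subset(\Theta^s\wedge\Theta)\cup(\Theta\wedge\Theta^s)
\subset(\Theta\wedge\Theta)^s.
\end{equation}
Using (\ref{kun}), we obtain a filtered map
$$g:\nu\Phi^\bullet\xrightarrow{\ \Delta\ }\nu\Theta^\bullet\ot\nu\Theta^\bullet
\xrightarrow{f_N\ot f_N}\bs_\bullet\ot\bs_\bullet\to\bs_\bullet.$$
We claim that every $\gr^sg$ is null. This is clear for $s<0$, since
$\gr^s(\Theta\wedge\Theta)$ is then trivial. For $s\ge0$, (S3) gives
$$\gr^sg\in[\nu\gr^s\Phi,\Si^{0,-s}\bs/\tau]=\ext_\ca^{s,s}(\ft,H^*\gr^s\Phi).$$

For $s=0$ this group injects into $H^0(\Phi^0)$, by Lemma \ref{hom}(1). The image
of $\gr^0g$ is the class induced by $\gamma_{2N}$ on $\Phi^0=\Theta^1_{2N}$, namely
$c_1(\xi)^{2N}$ times the Thom class. It is zero by Lemma \ref{hom}(2).

Let $s>0$. By (\ref{edge}), the only components of
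$\gr^s\Delta:\gr^s\Phi\to\bigvee_{a+b=s}\gr^a\Theta\wedge\gr^b\Theta$ which can be
nonzero are $\Delta_{s,0}$ and $\Delta_{0,s}$. With $\phi_a=\gr^af_N$, we have
$$\gr^sg=(\phi_s\cdot\phi_0)\circ\nu\Delta_{s,0}
+(\phi_0\cdot\phi_s)\circ\nu\Delta_{0,s}.$$
Since $\gr\bs_\bullet$ is commutative, the second term equals
$(\phi_s\cdot\phi_0)\circ\nu(\sigma\Delta_{0,s})$, where $\sigma$ interchanges the
factors. All the filtrations are injective in homology, so $(\gr\Delta)_*$ is the
associated graded of the coproduct of $H_*(X)$. Therefore $\sigma\Delta_{0,s}$ and
$\Delta_{s,0}$ agree in homology, and induce the same homomorphism of Ext groups.
The two terms are thus equal elements of an $\ft$-vector space, and their sum is
zero. This proves the claim.

By Lemma \ref{lift}, $g$ lifts to $\nu\Phi^\bullet\to\bs_{\bullet+1}$. After
reindexing, this is a filtered map
$f_{2N}:\nu\Theta_{2N}^\bullet\to\bs_\bullet$. Its component of index 0 becomes
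$\gamma_{2N}$ when $\tau$ is inverted. Since $\nu$ is fully faithful, that
component is $\nu\gamma_{2N}$.

\smallskip\noindent{\it Step 3: general $N$.}
If $\binom{N+N'}N$ is odd, then $\Delta$ is a filtered map by Lemma \ref{wt}(1).
We may then take $f_{N+N'}$ to be the composite of $\Delta$, $f_N\ot f_{N'}$, and
the multiplication of $\bs_\bullet$. Adding the binary digits of $N$ one at a time
completes the construction.
\end{proof}

\section{Proof of the vanishing theorem}\label{vansect}
It remains to establish Theorem \ref{van}. We separate $\nu T_m$ into a
$v_1$-torsion part, which has a line of slope $1/6$, and a $v_1$-periodic part,
which is controlled by increasing $m$. Throughout, $m$ is odd, $k=2n-1-m$, and all
constants are independent of $n$ and $m$.

For $\mu>0$, let $\cv(\mu,c)$ be the class of synthetic spectra $F$ with
$\pi_{a,s}F=0$ whenever $s>\mu a+c$. We say that $F$ has slope $\mu$ if it lies in
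some $\cv(\mu,c)$. Each class $\cv(\mu,c)$ is closed under extensions, retracts,
sums, and filtered colimits, and
\begin{equation}\label{shift}
\Si^{a,s}\cv(\mu,c)=\cv(\mu,c+s-\mu a).
\end{equation}
In particular it is closed under $F\mapsto F/\tau$.

We use the theorem of Anderson and Davis \cite{AD}: if a bounded below
$\ca$-module $H$ is acyclic for each Milnor element $P^i_j$ with $i<j$ of degree
less than $d$, then $\ext_\ca^{s,t}(H,\ft)=0$ for $t<ds-c$, for some $c$. The
first such elements are $Q_0$, $Q_1$, $P^1_2$, $Q_2$, of degrees 1, 3, 6, 7. So, by
(S4), for a finite spectrum $E$, $\nu E$ has slope $1/2$, $1/5$, or $1/6$ if $H^*E$
is acyclic for the first one, two, or three of these, respectively.

Let $M$ be the mod 2 Moore spectrum, and $Y=M\wedge C\eta$. By (S1), $\nu C\eta$ is
the cofiber of a class $\teta\in\pi_{1,1}\bs$. We have $\teta^4=0$. Indeed,
$\ext_\ca(\ft,\ft)$ vanishes in stem 5, so $\tau^4$ embeds $\pi_{4,4}\bs$ in
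$\pi_{4,0}\bs=\pi_4(S^0)=0$.

\begin{lem}\label{unif} If $F\ot\nu Y$ has slope $\mu$, then there is a constant
$c$ such that $F\ot\nu T_m\in\cv(\mu,\mu k+c)$ for all $n$ and all odd $m$.
\end{lem}
\begin{proof} Since $\teta^4=0$, $\nu M$ is a retract of $\nu M\ot C(\teta^4)$,
which is built from four shifts of $\nu Y$. So $F\ot\nu M\in\cv(\mu,c)$ for some
$c$. By Lemma \ref{sq1}, the integral homology decomposition of $T_m$ has as its
layers wedges of $\Si^iM$ with $i\ge-k$. Its inclusions are injective in mod 2
homology. Now apply (S1) and (\ref{shift}).
\end{proof}

The next lemma uses a finite localization in the sense of \cite{Mi}. The
genericity argument in its last part is that of \cite{HPS}.

\begin{lem}\label{loc} There are a cofiber sequence $\Gamma\to\bs\to L$ and an
integer $c_0\ge0$ such that
\begin{enumerate}
\item $L\ot\nu E=0$ if $E$ is a wedge of suspensions of $H\ft$;
\item $L\ot\nu T_m\in\cv(\frac12,\frac k2+c_0)$;
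\item $\tau^{c_0}\pi_{a,s}(\Gamma\ot\nu T_m)=0$ whenever $s>\frac{a+k}6+c_0$.
\end{enumerate}
\end{lem}
\begin{proof} By \cite{DM81}, there is a map $v_1:\Si^2Y\to Y$ whose cofiber
$A_1$ has cohomology free of rank one over the algebra generated by $\sq^1$ and
$\sq^2$. The map $v_1$ is zero in homology, so $K=\nu A_1$ is the cofiber of a map
$\tilde v_1:\Si^{2,1}\nu Y\to\nu Y$. Let $K'$ be the cofiber of the evaluation
$K^\vee\ot K\to\bs$, where $K^\vee$ is the dual of $K$. Define
$$L=\operatorname{colim}(\bs\to K'\to K'\ot K'\to\cdots),$$
and let $\Gamma$ be the fiber of $\bs\to L$. The map $K\to K\ot K'$ is null, so
$L\ot K=0$. Also $\Gamma$ is built from objects of the form $K\ot F'$, so
$K\ot F=0$ implies $\Gamma\ot F=0$. Part (1) holds because such an $E$ is a retract of
$E\wedge A_1$.

Let $Y_\infty=\operatorname{colim}_i\Si^{-2i,-i}\nu Y$ be the telescope of
$\tilde v_1$. The map $\tilde v_1^i\ot1_K$ lies in
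$\pi_{2i,i}\nu(Y^\vee\wedge A_1^\vee\wedge Y\wedge A_1)$. This synthetic spectrum has
slope $1/5$, so the map is null for large $i$. Hence $K\ot Y_\infty=0$, and
$L\ot Y_\infty\simeq Y_\infty$. The fiber of $\nu Y\to Y_\infty$ has an exhaustive
increasing filtration with layers
\begin{equation}\label{layers}\Si^{-2i-1,1-i}K,\qquad i\ge1,\end{equation}
so it is killed by $L$. Therefore $L\ot\nu Y\simeq Y_\infty$, and this fiber is
$\Gamma\ot\nu Y$. Since $\nu Y$ has slope $1/2$, so does $Y_\infty$, by
(\ref{shift}). Part (2) now follows from Lemma \ref{unif}.

For (3), let $Z$ be the complex $DA(1)$ (see \cite{Mat}). It has eight cells, all of
even dimension, and its cohomology is the double of the algebra generated by
$\sq^1$ and $\sq^2$. Thus $Q_0$ and $Q_1$ act trivially on $H^*Z$, while $P^1_2$, the
double of $Q_1$, acts acyclically. The coproduct of $P^1_2$ is
$P^1_2\ot1+Q_1\ot Q_1+1\ot P^1_2$, whose middle term vanishes on
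$H^*Z\ot H^*A_1$. By the K\"unneth theorem, this module is acyclic for $Q_0$,
$Q_1$, and $P^1_2$. So $\nu Z\ot K$ has slope $1/6$. By (\ref{shift}), the shifts in
(\ref{layers}) raise the intercept by $\frac76-\frac{2i}3\le\frac12$. Hence
$\nu Z\ot\Gamma\ot\nu Y$ has slope $1/6$, and Lemma \ref{unif} applies to
$\nu Z\ot\Gamma$.

Call $F$ good if there is an integer $c\ge0$ such that
$$\tau^c\pi_{a,s}(F\ot\Gamma\ot\nu T_m)=0\quad\text{for }s>\tfrac{a+k}6+c,$$
for all $n$ and all odd $m$. We have just shown that $\nu Z$ is good. Good objects
are closed under shifts, retracts, and extensions; in an extension the two
constants add. An object on which a power of $\tau$ is null is good.

Let $E_1\to E_2\to E_3$ be a cofiber sequence of finite spectra. The comparison map
from the cofiber of $\nu E_1\to\nu E_2$ to $\nu E_3$ has a cofiber which is compact
and vanishes on inverting $\tau$. A power of $\tau$ is null on such an object. It
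follows that the finite spectra $E$ with $\nu E$ good form a thick subcategory.
It contains $Z$, which has nonzero rational homology. By the thick
subcategory theorem \cite{HS}, it contains $S^0$. This is (3).
\end{proof}

The parity of $n$ enters only in the following calculation. Let $E(1)$ be the
exterior algebra on $Q_0$ and $Q_1$.

\begin{lem}\label{free} If $n$ is even, then $H^*(T_{m+2})\to H^*(T_m)$ factors,
as a map of $E(1)$-modules, through a bounded below free module of finite type.
\end{lem}
\begin{proof} On a Thom class, $Q_1$ acts by the sum of the cubes of the
Stiefel--Whitney roots. For $\rho$ this sum is $x^3+y^3+(x+y)w$. Since $n$ is even
and $m$ is odd,
$$Q_0U=xU,\qquad Q_1U=(x^3+(x+y)w)U,\qquad Q_1w=(x^3+y^3+(x+y)w)w.$$
Also $Q_1x=x^4$ and $Q_1y=y^4$. For $z=(w+y^2)U$, the relation $xy=0$ gives
\begin{equation}\label{calc}
Q_0z=ywU,\qquad Q_1z=0,\qquad Q_1(xU)=x^2wU.
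\end{equation}
For $f\in\Lambda$ we have $Q_1(fU)\equiv(x+y)fwU$ mod $\Lambda U$. Multiplication
by $x+y$ is injective on $\Lambda$, and its cokernel has basis $1,y$. Hence
$$H^*(T_m)=\ft[w^2]\ot\big(\Lambda U\oplus Q_1(\Lambda U)\oplus
\langle z,Q_0z\rangle\big),$$
and $Q_1$ is injective on $\Lambda U$.

Multiplication by $w^2$ commutes with $Q_0$ and $Q_1$. So
$H'=\ft[w^2]\ot\langle z,Q_0z\rangle$ is a sum of copies of $E(1)/(Q_1)$, and its
inclusion is an isomorphism on $Q_1$-homology. Both $H'$ and $H^*(T_m)$ are
$Q_0$-acyclic. The quotient is bounded below and acyclic for $Q_0$ and $Q_1$, and is
therefore free over $E(1)$ (\cite{AM}). Thus $H^*(T_m)$ is the sum of $H'$ and a
free module. The same holds for $T_{m+2}$.

The map in the lemma is multiplication by $x^2$, once the Thom classes are
identified. By (\ref{calc}), it takes the generator $w^{2j}z$ to
$x^2w^{2j+1}U=Q_1(xw^{2j}U)$. On the summand generated by $w^{2j}z$, it therefore
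factors through the map $E(1)/(Q_1)\to E(1)$ which sends 1 to $Q_1$. On the free
summand there is nothing to prove.
\end{proof}

Let $R=\nu ko/\tau$, where $ko$ is connective real $K$-theory.

\begin{lem}\label{null} If $n$ is even, then
$R\ot L\ot\nu T_m\to R\ot L\ot\nu T_{m+8}$ is null.
\end{lem}
\begin{proof} There is a natural isomorphism
$H^*(ku\wedge T_m)\cong\ca\ot_{E(1)}H^*(T_m)$. By Lemma \ref{free}, the map
$H^*(ku\wedge T_{m+2})\to H^*(ku\wedge T_m)$ factors through a free $\ca$-module.
This module is $H^*E$ for a wedge $E$ of suspensions of $H\ft$. By (S3),
$$\nu(ku\wedge T_m)/\tau\to\nu(ku\wedge T_{m+2})/\tau$$
factors through $\nu E/\tau$. By Lemma \ref{loc}(1), it becomes null on tensoring
with $L$.

Since $ku\simeq ko\wedge C\eta$, this says that
$g:R\ot L\ot\nu T_m\to R\ot L\ot\nu T_{m+2}$ becomes null on tensoring with
$C\teta$. Hence $g$ factors through multiplication by $\teta$ on its target.
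Multiplication by $\teta$ is natural, so a composite of four such maps factors
through $\teta^4=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
Let $I$ be the fiber of the unit $\bs\to R$. Factoring the unit through $\bs/\tau$
gives a cofiber sequence
$$\bs^{0,-1}\to I\to\Si^{-1,1}\nu(ko/S^0)/\tau.$$
A minimal cell structure on $ko/S^0$ has cells only in dimensions $\ge4$, and its
skeleta inject in homology. So $\nu(ko/S^0)$ is built from spheres $\bs^{i,0}$
with $i\ge4$. By (\ref{shift}), tensoring with the left term lowers the intercept of
a line of slope $1/2$ by 1. Tensoring with the right term lowers it by at least
$2-\frac32=\frac12$. Lemma \ref{loc}(2) now gives
\begin{equation}\label{power}
I^{\ot r}\ot L\ot\nu T_m\in\cv(\tfrac12,\tfrac{k-r}2+c_0).
\end{equation}

By Lemma \ref{null}, for every odd $j$ the map $L\ot\nu T_j\to L\ot\nu T_{j+8}$
lifts to $I\ot L\ot\nu T_{j+8}$. Composing $r$ such lifts shows that
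$$L\ot\nu T_{m-8r}\to L\ot\nu T_m$$
factors through the object in (\ref{power}). Take $c=2c_0+1$. For $r\ge k+c$ the
intercept in (\ref{power}) is negative, so this map is zero on $\pi_{0,s}$ for all
$s\ge0$.

Finally, let $\beta\in\pi_0(T_{m-8r})$ have Adams filtration at least $s>k/6+c$.
By (S4) it lifts to $\pi_{0,s}(\nu T_{m-8r})$. Let $\beta'$ be the image of such a
lift in $\pi_{0,s}(\nu T_m)$. We have shown that $\beta'$ maps to zero in
$\pi_{0,s}(L\ot\nu T_m)$, so it comes from $\pi_{0,s}(\Gamma\ot\nu T_m)$. By Lemma
\ref{loc}(3), $\tau^{c_0}\beta'=0$. Inverting $\tau$, we conclude that $\beta$ maps
to zero in $\pi_0(T_m)$.
\end{proof}

\end{document}
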